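\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=30mm]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cum}{cum}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1.}\ }

\begin{document}

\title[Complete Edgeworth expansion of linear eigenvalue statistics]{Complete Edgeworth expansion of linear eigenvalue statistics for sample covariance and Wigner matrices without Cram\'er's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $W$ be a normalized $N\times N$ sample covariance matrix built from $M\ge N$ samples, with no restriction on the growth of $M$, or a Wigner matrix. The entries are real and have finite moments of all orders. We prove that the distribution of $\Tr\varphi(W)$ has an Edgeworth expansion to every order whenever the smooth function $\varphi$ is not a polynomial on the limiting spectrum. No Cram\'er condition is needed, so the entries may be random signs. For such entries the condition on $\varphi$ cannot be removed. A local limit theorem at every polynomial scale follows. The main step is a bound on the characteristic function, in a sharp range of frequencies determined by the Chebyshev coefficients of $\varphi$.
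\end{abstract}

\section{Introduction}

Let $X=[X_{jk}]_{M\times N}$, $M\ge N$, have i.i.d.\ real entries with mean zero and variance one. Bai and Yin \cite{BY} showed that when $N/M\to0$ the eigenvalues of
\[
H=\sqrt{\frac MN}\Big(\frac1M X^TX-I\Big)
\]
follow the semicircle law, like those of a Wigner matrix. Bao \cite{Bao} carried this comparison two steps further. He found the corrections of orders $\sqrt{N/M}$ and $1/N$ to the expected Stieltjes transform, and he proved a central limit theorem (CLT) for $\Tr\varphi(H)$. For the corresponding results on Wigner matrices and on the regime $M\asymp N$ see \cite{KKP,BS,LP,Sh}, and for a CLT under four moments when $N/M\to0$ see \cite{CP}.

The expansion of the mean and the CLT are the first pieces of a larger object, the asymptotic expansion of the whole distribution of a linear statistic. Later work has approached it from two sides. The first is the rate in the CLT. In Kolmogorov distance, Bao and He \cite{BH} obtained $N^{-1/2+\epsilon}$ or $N^{-1+\epsilon}$ for Wigner matrices. Cui, Hu, Bai and Hu \cite{CHBH} obtained $N^{-1/2+\epsilon}$ for sample covariance matrices with $M\asymp N$ and general population covariance. Landon \cite{Lan} found the $N^{-1/2}$ correction to the characteristic function for generalized Wigner matrices. The second is the study of higher cumulants: see \cite{BMG} for polynomials, \cite{EK} for resolvents, and \cite{CN} for smooth functions of Gaussian and Haar matrices.

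For general entries we know of no result that describes the distribution function to a precision better than $1/N$. Cumulants alone cannot do this. Already for sums of independent variables, the Edgeworth series needs an extra hypothesis such as Cram\'er's condition, and it fails for lattice laws \cite{BR}. The same obstruction occurs here, since traces of powers of a sign matrix are lattice valued. We show that polynomials are the only obstruction.

We treat two models together.
\begin{itemize}
\item In the \emph{covariance case}, $X$ is as above, $s=\sqrt{N/M}\in(0,1]$, and
\[
W=H-sI=\frac{X^TX-(M+N)I}{\sqrt{MN}}. \tag{1.1}
\]
The shift makes $[-2,2]$ the limiting spectrum for every $s$.
\item In the \emph{Wigner case}, $W=X/\sqrt N$, where $X$ is a real symmetric $N\times N$ matrix with independent entries on and above the diagonal. Those above the diagonal are i.i.d.\ with mean zero and variance one. Those on it are i.i.d.\ with mean zero. The parameters $M$ and $s$ are then to be ignored.
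\end{itemize}
The entry laws are fixed and have finite moments of all orders. Nothing else is assumed about them. We write $\kappa_h$ for the $h$-th cumulant of an entry, and $\kappa_h'$ for that of a diagonal entry in the Wigner case.

Let $C_b^\infty$ be the space of real functions on $\R$ which are bounded together with each of their derivatives. Put $\LL[\varphi]=\Tr\varphi(W)$ and $\xi^\circ=\xi-\E\xi$. In terms of the Chebyshev coefficients $c_j=c_j(\varphi)=\frac2\pi\int_0^\pi\varphi(2\cos\theta)\cos j\theta\,d\theta$, the limiting variance of $\LL[\varphi]$ is
\[
V[\varphi]=\frac12\sum_{j\ge1}jc_j^2+
\begin{cases}
\frac14\kappa_4c_1^2&\text{in the covariance case},\\[2pt]
\frac12\kappa_4c_2^2+\frac14(\kappa_2'-2)c_1^2&\text{in the Wigner case}.
\end{cases}\tag{1.2}
\]
We denote the associated bilinear form by $V[\varphi,\psi]$.

Call $\varphi=(\varphi_1,\dots,\varphi_k)\in(C_b^\infty)^k$ \emph{admissible} if no nontrivial linear combination of its components coincides with a polynomial on $[-2,2]$. Since $V[\psi]\ge\frac12\sum_{j\ge3}jc_j(\psi)^2$, the matrix $(V[\varphi_i,\varphi_j])$ is then positive definite. Let $g$ be the centered Gaussian density on $\R^k$ with this covariance. For a vector $\varphi$, the statistic $\LL[\varphi]$ is defined componentwise.

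\head{Theorem 1.1} \emph{Let $\varphi$ be admissible. There are polynomials $P_j(x;s)$ in $x\in\R^k$, with coefficients that are $C^\infty$ in $s\in[0,1]$, such that for every $K\ge0$ and all $M\ge N$,
\[
\sup_B\bigg|\Prob\{\LL^\circ[\varphi]\in B\}-\int_Bg(x)\Big(1+\sum_{j=1}^KN^{-j/2}P_j(x;s)\Big)dx\bigg|\le C_KN^{-(K+1)/2}, \tag{1.3}
\]
where $B$ runs over the convex Borel subsets of $\R^k$. The polynomial $P_j$ depends on the entry laws only through their moments of order at most $j+4$. In the covariance case $P_j=0$ for odd $j$, so the expansion is in powers of $1/N$.}

\emph{Conversely, in the covariance case, if the entry law has finite support and $\varphi\in(C_b^\infty)^k$ is not admissible, then no such expansion exists, even along $M=2N$.}

\head{Remark 1.1} Since $K$ is arbitrary, (1.3) contains a local limit theorem at every polynomial scale. For any fixed $A$, and convex sets $B$ of volume at least $N^{-A}$ inside a fixed ball,
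\[
\Prob\{\LL^\circ[\varphi]\in B\}=\big(1+O(N^{-1/2})\big)\int_Bg(x)\,dx .
\]
In the covariance case the relative error is $O(1/N)$.

\head{Remark 1.2} The proof gives constants that are uniform over compact families of admissible functions in $(C_b^\infty)^k$. In particular, Theorem 1.1 applies jointly to the real and imaginary parts of $\Tr(H-z)^{-1}=\Tr(W-(z-s))^{-1}$ at finitely many points of the upper half plane. The centering $\E\LL[\varphi]$ also has a complete expansion (Proposition 3.4). Taylor expansion in $s$ then continues both results of \cite{Bao} to all orders in $1/N$ and $\sqrt{N/M}$. The price is that we need all moments and smooth test functions, which the CLT itself does not.

\medskip
Theorem 1.1 rests on the following substitute for Cram\'er's condition.

\head{Theorem 1.2} \emph{Let $d$ be a positive integer. Put $\ell=2d$ in the covariance case and $\ell=d$ in the Wigner case, and assume $\ell\ge3$. If $\varphi\in C_b^\infty$ and $c_d(\varphi)\ne0$, then for all $\epsilon,A>0$ and all $M\ge N$,
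\[
\big|\E e^{it\LL[\varphi]}\big|\le CN^{-A}\qquad\text{for }\ N^\epsilon\le|t|\le N^{\ell/2-\epsilon}. \tag{1.4}
\]
The constant $C$ depends on $\varphi$ only through a lower bound on $|c_d(\varphi)|$ and upper bounds on $\varphi$ and its derivatives.}

\head{Remark 1.3} The exponent $\ell/2$ is sharp in both models. Take entries $\pm1$, with $M=N$ in the covariance case, and let $\varphi(x)=x^d$ on a large interval. By Lemma 2.1 below, $\LL[\varphi]\in N^{-\ell/2}\mathbb Z$ with probability tending to one. So the characteristic function tends to one at $t=2\pi N^{\ell/2}$.

\medskip
To prove (1.4) we duplicate $\ell$ groups of indices and apply the Cauchy--Schwarz inequality $\ell$ times. Decoupling of this kind appears in \cite{CTV}, and in the local limit theorems for subgraph counts of \cite{Ber,SS}. Here it replaces $\LL$ by an alternating sum $D$ of linear statistics of overlapping matrices. If each group holds a fraction $a$ of the indices, then $D$ has standard deviation of order $a^{\ell/2}$. We choose $a$ so that $t$ is only a moderately large frequency for $D$.

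It remains to show that $D$ is very close to Gaussian \emph{relative to its own small scale}. For this we use the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, which was applied to cumulants in \cite{CN}. The new point is to make the size of the groups an additional variable of the polynomial. Then only an order of vanishing has to be found combinatorially, and Markov's inequality supplies all the estimates.

Section 2 collects the tools and defines $D$. Section 3 expands the cumulants, using two lemmas that are proved in Section 4. Section 5 proves the expansion (1.3) and Theorem 1.2. Two technical lemmas and the converse part of Theorem 1.1 are left to the Appendix. Constants $C,c$ may change between occurrences and never depend on $N$, $M$ or $t$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$. We assume that $N$ is large wherever this is needed.

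\section{Preliminaries And Decoupling}

We write $\cum(Z_1,\dots,Z_r)$ for the joint cumulant, $\cum_r(Z)=\cum(Z,\dots,Z)$, and $\|p\|_R=\max_{|x|\le R}|p(x)|$. The Chebyshev polynomials are $T_j(\cos\theta)=\cos j\theta$.

We use the following form of the known CLT \cite[Theorems 1 and 2]{Sh}. \emph{If $\varphi$ is smooth and compactly supported, then $\LL^\circ[\varphi]$ converges in law to $\mathcal N(0,V[\varphi])$ in the Wigner case, and in the covariance case when $M/N$ is a fixed rational number.} After an affine change of variable, (1.2) is the usual Chebyshev form of the integrals given there.

\head{Lemma 2.1} \emph{Suppose that all entries of $X$ are bounded by $\tau\ge1$, and put $R=C_0\tau^2$ with a large absolute constant $C_0$. Then $\Prob\{\|W\|>R\}\le4e^{-N}$. If $p$ is a polynomial of degree at most $q$ and $qr\le N$, then $\|\LL[p]\|_{L^r}\le2N\|p\|_R$.}

\begin{proof}
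Let $x\ge0$. By \cite[Corollary 4.4.8 and Theorem 4.6.1]{Ver}, the following hold with probability at least $1-4e^{-x}$. In the Wigner case $\|X\|\le C\tau(\sqrt N+\sqrt x)$. In the covariance case $\|M^{-1}X^TX-I\|\le C\tau^2\max(\delta,\delta^2)$, where $\delta=(\sqrt N+\sqrt x)/\sqrt M$. So in both cases
\[
\Prob\{\|W\|>C\tau^2(1+x/N)\}\le4e^{-x}.
\]
This gives the first claim, and also $\E\|W\|^h\le(R/2)^h$ for $1\le h\le N$. The second claim now follows from Chebyshev's extremal inequality $|p(x)|\le\|p\|_R\max(1,2|x|/R)^q$.
\end{proof}

\head{Lemma 2.2} \emph{Let $\Pi$ be a polynomial in at most four variables, of degree at most $Q$ in each. Suppose that $|\Pi|\le B$ on a subset of the unit cube which is $(16Q^2)^{-1}$-dense in the maximum norm. Then every partial derivative of $\Pi$ of order $h\ge0$ is bounded on the cube by $2B(2Q^2)^h$.}

\begin{proof}
By Markov's inequality, each differentiation multiplies the supremum over the cube by at most $2Q^2$. In particular $\sup|\Pi|\le B+\frac12\sup|\Pi|$.
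\end{proof}

The next lemma is a simple instance of the method of cumulants \cite{SaS}. It is proved in the Appendix.

\head{Lemma 2.3} \emph{Let $Z$ be bounded and centered, let $r_0\ge4$ be even, and let $\rho>0$. Assume that $\rho^2\Var Z\le r_0$ and $\sum_{r=3}^{r_0}|\cum_r(Z)|\rho^r/r!\le1$. Then for real $u$ with $|u|\le\rho/e^2$,}
\[
\bigg|\E e^{iuZ}-\exp\Big(\sum_{r=2}^{r_0}\cum_r(Z)\frac{(iu)^r}{r!}\Big)\bigg|\le9e^{-r_0}.
\]

We now define the decoupled statistic. Think of the entries of $X$ as sitting on the edges of a graph. In the Wigner case it is the complete graph with loops on $N$ vertices. In the covariance case it is the complete bipartite graph on $M$ rows and $N$ columns.

Fix $\ell\ge1$, even in the covariance case, and an integer $n\ge1$ with
\[
a:=n/N\le1/(\ell+1).
\]
Choose disjoint sets of vertices $J_1,\dots,J_\ell$. In the Wigner case each has $n$ elements. In the covariance case, half of them consist of $n$ columns and the other half of $m$ rows, where $1\le m\le aM$. We put $\lambda=m/(aM)$.

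Enlarge the graph by adding, for each $j$, a set $J_j'$ of new vertices of the same kind and number as $J_j$. Put independent entries, with the appropriate laws, on all new edges. For $\omega\in\{0,1\}^\ell$ let $W^\omega$ be the matrix obtained by using $J_j'$ in place of $J_j$ whenever $\omega_j=1$. Each $W^\omega$ has the law of $W$. Define
\[
D[p]=\sum_{\omega\in\{0,1\}^\ell}(-1)^{\omega_1+\dots+\omega_\ell}\Tr p(W^\omega). \tag{2.1}
\]
For $\ell=0$ we set $n=N$, $a=1$ and $D[p]=\LL[p]$.

\head{Lemma 2.4} \emph{For real $t$ we have $|\E e^{it\LL[p]}|^{2^\ell}\le|\E e^{itD[p]}|$.}

\begin{proof}
Let $D_j$ be the part of the sum (2.1) with $\omega_{j+1}=\dots=\omega_\ell=0$. Then $D_j=D_{j-1}-D_{j-1}'$, where $D_{j-1}'$ is $D_{j-1}$ with $J_j'$ in place of $J_j$. Let $\mathcal F$ be generated by the entries on edges that do not touch $J_j\cup J_j'$. Edges between $J_j$ and $J_j'$ are never used, so $D_{j-1}$ and $D_{j-1}'$ are i.i.d.\ given $\mathcal F$. Hence
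\[
\E e^{itD_j}=\E\big|\E\{e^{itD_{j-1}}\mid\mathcal F\}\big|^2\ge|\E e^{itD_{j-1}}|^2 .
\]
Iterating from $D_0=\LL[p]$ proves the lemma.
\end{proof}

\section{Asymptotic Expansion For The Cumulants}

We first state two lemmas, which are proved in Section 4. The first describes the coefficients of the expansion.

\head{Lemma 3.1} \emph{For $r\ge1$ and $j\ge-2$ there are $r$-linear forms $b_{r,j}(\varphi_1,\dots,\varphi_r;s)$ on $C^\infty(\R)$ such that, for polynomials $p_i$,
\[
\cum(\LL[p_1],\dots,\LL[p_r])=\sum_{j\ge-2}N^{-j/2}b_{r,j}(p_1,\dots,p_r;s), \tag{3.1}
\]
the sum being finite. They have the following properties.}

(i) \emph{$b_{r,j}=0$ if $r\ge2$ and $j<r-2$. In the covariance case also $b_{r,j}=0$ for odd $j$.}

(ii) \emph{$b_{r,j}$ is a polynomial in the entry cumulants of order at most $j+4$. Its coefficients are $r$-linear forms which do not depend on the entry laws and are $C^\infty$ in $s\in[0,1]$. These forms, and each of their $s$-derivatives, are bounded by $C\prod_i\|\varphi_i\|_{C^h[-R_0,R_0]}$ for some $C$ and $h$, where $R_0=R_0(r,j)$.}

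\medskip
The second lemma is the main estimate of the paper. Its constants depend neither on $\tau$ nor on the entry laws.

\head{Lemma 3.2} \emph{Let the entries be bounded by $\tau\ge1$, and let $R=C_0\tau^2$. Let $p_1,\dots,p_r$ be polynomials of degree at most $q$, where $q\ge1$, with $\|p_i\|_R\le1$. Assume $n\ge256q^2r^2$.}

(i) \emph{If $r\ge2$, then with $C=C(\ell)$,}
\[
|\cum(D[p_1],\dots,D[p_r])|\le(2qr)^{Cr}a^{\ell r/2}n^{-(r-2)/2}. \tag{3.2}
\]

(ii) \emph{If $\ell=0$ and $J\ge0$, then the terms with $j>J$ in (3.1) sum to at most $Cq^CN^{-(J+1)/2}$ in absolute value, with $C=C(r,J)$.}

\medskip
To apply these lemmas we must truncate the entries, and for that $M$ should be at most polynomial in $N$. The following lemma, proved in the Appendix, allows this.

\head{Lemma 3.3} \emph{Consider the covariance case and $\varphi\in(C_b^\infty)^k$. Let $G\in C^3(\R^k)$, and let $\|G\|$ bound its derivatives of order at most three on the cube $\{x:|x_i|\le N\|\varphi_i\|_\infty\}$. Then the values of $\E G(\LL[\varphi])$ for two sample sizes $M,M'\ge M_0\ge N$ differ by at most $C\|G\|N^5M_0^{-1/2}$.}

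\medskip
Take for $G$ a monomial or a function $e^{it\cdot x}$, and recall that the $b_{r,j}$ are Lipschitz in $s$. We see that an estimate of prescribed polynomial precision, on a fixed cumulant or on the characteristic function at polynomially bounded frequencies, need only be proved for
\[
M\le N^{C_1}, \tag{3.3}
\]
where $C_1$ is an arbitrary fixed constant. We assume (3.3) whenever we truncate.

Fix a scalar $\varphi\in C_b^\infty$ and a small $\gamma\in(0,1/24]$. Set
\[
\tau=N^{\gamma/4},\qquad R=C_0\tau^2,\qquad q=\lceil N^\gamma\rceil .
\]
Truncate the entries at $\tau/4$ and center them. Then rescale them to variance one, except on the diagonal of a Wigner matrix. The new entries are bounded by $\tau$. We mark the objects built from them with a tilde. Since all moments are finite, every fixed cumulant of the entries changes by a negligible amount. Also $\|W-\widetilde W\|$ is negligible outside an event of negligible probability.

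Let $p$ be the partial sum of degree $q$ of the expansion of $\varphi$ on $[-R,R]$ in the polynomials $T_j(x/R)$. The $j$-th coefficient is $O((R/j)^A)$ for every $A$, and the $h$-th derivative of $T_j(x/R)$ is at most $j^{2h}$ on this interval. As $q/R\ge cN^{\gamma/2}$, the norm $\|\varphi-p\|_{C^h[-R,R]}$ is negligible for each $h$. In particular $\|p\|_R\le C$. We claim that for fixed $r$ and $j$,
\[
\big\|\LL[\varphi]-\widetilde\LL[p]\big\|_{L^r}\quad\text{and}\quad b_{r,j}(\varphi,\dots,\varphi;s)-\tilde b_{r,j}(p,\dots,p;s)\quad\text{are negligible.} \tag{3.4}
\]
Indeed, $\LL[\varphi]-\widetilde\LL[\varphi]$ is always $O(N)$, and by Weyl's inequality it is at most $CN\|W-\widetilde W\|$. The difference $\widetilde\LL[\varphi]-\widetilde\LL[p]$ is negligible when $\|\widetilde W\|\le R$. On the complementary event we use Lemma 2.1 and the Cauchy--Schwarz inequality. The second statement in (3.4) follows from Lemma 3.1(ii).

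\head{Proposition 3.4} \emph{For $\varphi\in C_b^\infty$, $r\ge1$ and $J\ge0$, uniformly in $M\ge N$,
\[
\cum_r(\LL[\varphi])=\sum_{j=-2}^JN^{-j/2}b_{r,j}(\varphi,\dots,\varphi;s)+O\big(N^{-(J+1)/2}\big). \tag{3.5}
\]
Moreover $b_{2,0}(\varphi,\psi;s)=V[\varphi,\psi]$ for all smooth $\varphi,\psi$ and all $s$.}

\begin{proof}
Apply Lemma 3.2(ii) to $\widetilde\LL[p]$ with $J+1$ in place of $J$. Choose $\gamma$ so small that $q^C\le N^{1/2}$. Then (3.4) and Lemma 3.1(ii) give (3.5).

Now let $\varphi$ be compactly supported and let $s^2$ be a fixed rational number. By (3.5) and Lemma 3.1(i), the cumulants of $\LL^\circ[\varphi]$ converge to those of $\mathcal N(0,b_{2,0}(\varphi,\varphi;s))$. The CLT quoted in Section 2 identifies this variance as $V[\varphi]$. The identity extends to all $s$ by continuity. It extends to all smooth $\varphi$ because both sides depend only on the restriction of $\varphi$ to a compact interval. The form $b_{2,0}$ is symmetric by (3.1), so polarization completes the proof.
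\end{proof}

\section{Cumulant Estimates}

We need one fact about walks. Part (i) is essentially \cite[Lemma 2.1.34]{AGZ}. Part (ii) will produce the factor $a^{\ell r/2}$ in (3.2).

\head{Lemma 4.1} \emph{Let a connected multigraph with $v$ vertices, loops allowed, be the union of $r\ge2$ closed walks of total length $\Lambda$. Suppose that every edge is traversed at least twice in total, and that every walk shares an edge with another walk. Let $\nu(x)$ be the number of walks that visit the vertex $x$. Call $x$ shared if $\nu(x)\ge2$, and private otherwise. Then}
\[
\text{(i)}\quad\Lambda-2v\ge r-2,\qquad\qquad\text{(ii)}\quad\Lambda-2v\ge\sum_{x\ \mathrm{shared}}(\nu(x)-2).
\]

\begin{proof}
(i) Fix a spanning tree, and suppose that $r'$ of the walks use an edge outside it. Each of the other $r-r'$ walks traverses each of its edges an even number of times. Let each of these walks select one of its shared edges. A tree edge selected by $h$ walks is traversed at least $h+2$ times: at least twice if $h=0$, three times if $h=1$, and $2h$ times if $h\ge2$. Hence $\Lambda\ge r'+2(v-1)+(r-r')$.

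(ii) Consider one walk, with $v_1$ shared and $v_2$ private vertices. Choose its starting point so that its last step runs along a shared edge $e$. Both ends of $e$ are shared, and one of them is the starting point. Every other vertex $x$ of the walk is first entered along some edge $e_x$, and these edges are distinct. This accounts for $v_1+v_2-1$ steps.

If $x$ is private, no other walk uses $e_x$. So $e_x\ne e$, and our walk traverses $e_x$ a second time. This gives $v_2$ further steps. The last step has not been counted yet. Thus the walk has length at least $v_1+2v_2$. Summing over the walks,
\[
\Lambda\ge\sum_{x\ \mathrm{shared}}\nu(x)+2\,\#\{\text{private vertices}\},
\]
which is (ii).
\end{proof}

Next we expand $\cum(D[p_1],\dots,D[p_r])$ exactly. Here $\deg p_i\le q$, and either $r\ge2$ or $\ell=0$. For now the entries need not be bounded.

In the Wigner case we expand each $p_i(W)$ in powers of $W$. In the covariance case we write $W=Y^TY-(s+s^{-1})I$ with $Y=(MN)^{-1/4}X$, and expand in powers of $Y^TY$. Zeroth powers contribute only when $r=1$, and then give a multiple of $N$. The trace of a positive power is a sum over closed walks of the product of the entries along the walk. In the alternating sum (2.1), a walk $w$ in the enlarged graph receives the weight
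\[
\varepsilon(w)=\prod_{j=1}^\ell\big(\mathbf 1\{w\text{ avoids }J_j'\}-\mathbf 1\{w\text{ avoids }J_j\}\big). \tag{4.1}
\]

Consider $r$ walks of total length $\Lambda\le2qr$. By the Leonov--Shiryaev formula \cite{LS}, the joint cumulant of the $r$ products of entries is a sum over those partitions of the $\Lambda$ steps into blocks which connect the $r$ walks. Each partition contributes the product, over its blocks, of the joint cumulants of the entries in the block. Blocks of size one give zero. In the covariance case, a block of size $h\ge2$ gives $\kappa_h$ times the indicator that its steps have the same row and the same column. In the Wigner case it gives
\begin{multline*}
\kappa_h\sum_{\sigma\subset\{2,\dots,h\}}\mathbf 1\{\text{the $h$ steps coincide after those in $\sigma$ are reversed}\}\\
+(\kappa_h'-2^{h-1}\kappa_h)\,\mathbf 1\{\text{all $2h$ endpoints coincide}\}. \tag{4.2}
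\end{multline*}

Multiplying out, we get a finite sum over \emph{patterns}. A pattern consists of the partition and, in the Wigner case, one term of (4.2) for each block. Making the identifications it prescribes, we obtain a connected multigraph whose edges are the blocks. This multigraph is the union of $r$ closed walks, and it satisfies the hypotheses of Lemma 4.1 if $r\ge2$. Its $v$ vertices are then labelled \emph{freely}, with repetitions allowed, by vertices of the enlarged graph, rows by rows and columns by columns.

The weights (4.1) depend only on the \emph{type} of each label, that is, on which set $J_j$ or $J_j'$, if any, contains it. Call a vertex \emph{special} if its label lies in one of these sets. In the Wigner case there are $Na$ labels of each special type and $N(1-\ell a)$ others. In the covariance case the corresponding numbers are $Na$ and $N(1-\ell a/2)$ for a column, and $M\lambda a$ and $M(1-\ell\lambda a/2)$ for a row.

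Put $\alpha=\sqrt a$ and $\beta=n^{-1/2}$, so that $N^{-1/2}=\alpha\beta$. Including the normalization of the entries, an assignment of types with $u$ special vertices contributes a multiple of
\[
N^{v-\Lambda/2}a^u\,s^{\Lambda/2-2v'}=\alpha^{\Lambda-2v+2u}\beta^{\Lambda-2v}s^{\Lambda/2-2v'} \tag{4.3}
\]
times a polynomial in $a$ and $\lambda$. Here $v'\le\Lambda/2$ is the number of row vertices, and the power of $s$ is absent in the Wigner case.

Let $r\ge2$. Fix the types of the shared vertices, and suppose that for some $i$ and $j$ the $i$-th walk has no shared vertex of type $J_j$ or $J_j'$. Interchange these two types on the private vertices of that walk. This reverses the sign of its weight (4.1), and it changes neither the other weights nor the number of labellings. So all such terms cancel.

In the remaining terms every walk visits at least $\ell$ shared special vertices. The sum of $\nu(x)$ over the shared special vertices is therefore at least $\ell r$. Lemma 4.1 now gives
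\[
\Lambda-2v\ge r-2,\qquad\Lambda-2v+2u\ge\ell r. \tag{4.4}
\]
For $r=1$ we have $\Lambda-2v\ge-2$, since a connected graph with at most $\Lambda/2$ edges has at most $\Lambda/2+1$ vertices.

We conclude that
\[
\Pi(\alpha,\beta,\lambda,s):=N^{-r}\cum(D[p_1],\dots,D[p_r]) \tag{4.5}
\]
is a polynomial in $\alpha,\beta,\lambda$ and a Laurent polynomial in $s$. Its degree in each variable is at most $Q:=4qr$. For $r\ge2$ it is divisible by $\alpha^{(\ell+2)r}\beta^{3r-2}$. When $\ell=0$ we have $\alpha=1$ and $\beta=N^{-1/2}$, and the coefficient of $\beta^{j+2r}$ defines $b_{r,j}$ on polynomials. Below, variables which do not occur in the case at hand are omitted.

\begin{proof}[Proof of Lemma 3.2]
Keep the entry laws and the $p_i$ fixed, and let $n,N,M,m$ vary subject to $n\ge n_0:=16Q^2=256q^2r^2$. The moment--cumulant formula and H\"older's inequality give $|\cum(Z_1,\dots,Z_r)|\le r^r\prod_i\|Z_i\|_{L^r}$. So by Lemma 2.1, at all these parameter values,
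\[
|\Pi|\le B:=(2^{\ell+1}r)^r. \tag{4.6}
\]

First, $\Pi$ contains no negative powers of $s$. To see this, fix $n$, $N$ and a rational $\lambda\in(0,1]$, and let $M\to\infty$ through values for which $\lambda aM$ is an integer. By (4.6), the coefficients of the negative powers vanish at the resulting point $(\alpha,\beta,\lambda)$. These coefficients are polynomials. There are infinitely many choices of $n$, then of $N$, then of $\lambda$, so they vanish identically.

Now regard $\Pi$ as a polynomial in the variables
\[
\sqrt{n_0}\,\beta=\sqrt{\frac{n_0}{n}},\qquad\sqrt{\ell+1}\,\alpha=\sqrt{\frac{(\ell+1)n}{N}},\qquad s=\sqrt{\frac NM},\qquad\lambda=\frac m{aM}.
\]
For an integer $h\ge1$, the set $\{\sqrt{h/h'}:h'\ge h\}$ is $1/h$-dense in $[0,1]$. The possible values of $\lambda$ are $1/(aM)$-dense, and $aM\ge n$. Choosing $n,N,M,m$ in this order, we see that (4.6) holds on a $1/n_0$-dense subset of the unit cube. By Lemma 2.2, the derivatives of $\Pi$ of order $h$ in these variables are at most $2B(2Q^2)^h$.

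Let $r\ge2$, and put $h_1=(\ell+2)r$ and $h_2=3r-2$. Since $\alpha^{h_1}\beta^{h_2}$ divides $\Pi$, Taylor's formula gives
\[
|\Pi|\le2B(2Q^2)^{h_1+h_2}\big(\sqrt{\ell+1}\,\alpha\big)^{h_1}\big(\sqrt{n_0}\,\beta\big)^{h_2}.
\]
Multiplying by $N^r=(\alpha\beta)^{-2r}$ proves (i). For $\ell=0$, Taylor's formula in $\beta$ to order $J+2r$ proves (ii). The same derivative bounds show that
\[
\sup_{0\le s\le1}|\partial_s^hb_{r,j}(p_1,\dots,p_r;s)|\le Cq^C,\qquad C=C(r,j,h). \tag{4.7}
\]
\end{proof}

\begin{proof}[Proof of Lemma 3.1]
For polynomials, (3.1) is the case $\ell=0$ of (4.5). The form $b_{r,j}$ collects the patterns with $\Lambda-2v=j$. So (i) follows from (4.4), and from the fact that $\Lambda$ is even in the covariance case.

Call a block \emph{diagonal} if it uses the last term of (4.2). Such a block is a loop, so $v$ is at most one plus the number of other blocks. Writing $|\mathcal B|$ for the size of a block $\mathcal B$, we get
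\[
j+2\ge\sum_{\mathcal B\text{ not diagonal}}(|\mathcal B|-2)+\sum_{\mathcal B\text{ diagonal}}|\mathcal B|.
\]
Hence all blocks have size at most $j+4$, and all but at most $j+2$ of them have weight $\kappa_2=1$. Thus $b_{r,j}$ is a polynomial of degree at most $j+2$ in $\kappa_3,\dots,\kappa_{j+4}$ and $\kappa_2',\dots,\kappa_{j+2}'$, with coefficients independent of the entry laws.

The cumulant vectors of bounded entry laws form a set with nonempty interior, as one sees by perturbing a uniform density by Legendre polynomials. By interpolation, each coefficient is therefore a fixed linear combination of the forms $b_{r,j}$ belonging to finitely many bounded laws. These laws satisfy (4.7) with a common value $R=R_0$.

Expand each $p_i$ in the polynomials $T_l(x/R_0)$. The $l$-th coefficient is at most $C_h(1+l)^{-h}\|p_i\|_{C^h[-R_0,R_0]}$. Applying (4.7) term by term, with $h$ large, gives the bounds in (ii) for polynomials. Polynomials are dense in $C^h[-R_0,R_0]$, so the forms extend to smooth functions with the same bounds.
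\end{proof}

\section{Edgeworth Expansion For Linear Eigenvalue Statistics}

We keep the notation of Section 3 for the truncation and for the polynomial $p$ which approximates $\varphi$. The first lemma shows that the rescaled statistic $D$ is nearly Gaussian. The second shows that it is not degenerate.

\head{Lemma 5.1} \emph{Fix $\ell\ge0$ and $\epsilon>0$, and let $\gamma$ be small enough in terms of them. Suppose $n\ge N^\epsilon$, and put $Z=a^{-\ell/2}\widetilde D^\circ[p]$. There is an integer $r_0\ge N^\gamma$ such that
\[
|\cum_r(Z)|\le n^{-(r-2)/4}\qquad(3\le r\le r_0) \tag{5.1}
\]
and, for real $u$ with $|u|\le N^\gamma$,
\[
\E e^{iuZ}=\exp\Big(\sum_{r=2}^{r_0}\cum_r(Z)\frac{(iu)^r}{r!}\Big)+O\big(e^{-N^\gamma}\big). \tag{5.2}
\]
The terms with $r\ge3$ in the exponent sum to at most one in absolute value.}

\begin{proof}
By (3.2) with $r=2$, we have $\Var Z\le N^{C_2\gamma}$ with $C_2=C_2(\ell)$. Put $\rho=e^2N^\gamma$, and let $r_0$ be the least even integer above $\rho^2N^{C_2\gamma}$. Then $qr_0\le N^{(C_2+4)\gamma}$. So for small $\gamma$ we have $n\ge256q^2r_0^2$ and $\rho^3\le n^{1/4}$, and (3.2) gives
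\[
|\cum_r(Z)|\le n^{r/12}n^{-(r-2)/2}\le n^{-(r-2)/4}\qquad(3\le r\le r_0).
\]
Since $\rho^r\le\rho^{3(r-2)}\le n^{(r-2)/4}$ for $r\ge3$, the hypotheses of Lemma 2.3 hold, and the remaining claims follow.
\end{proof}

\head{Lemma 5.2} \emph{Let $d$ and $\ell\ge3$ be related as in Theorem 1.2, and take $m=\lfloor aM\rfloor$ in the covariance case. If $\gamma$ is small enough in terms of $d$, then uniformly in $n$ and $M$,}
\[
\Var\widetilde D[p]\ge2^{-d}a^\ell\Big(\frac d2c_d(\varphi)^2-o(1)\Big).
\]

\begin{proof}
We use the familiar link between Chebyshev polynomials and cycles (compare \cite{FS}). For a simple cycle $\mathcal C$ of length $\ell$ in the original graph, let $X_{\mathcal C}$ be the product of the truncated entries along it. These variables are centered and orthonormal. Put $w=N^{-d/2}$ in the Wigner case and $w=(MN)^{-d/2}$ in the covariance case. The number of cycles is $\mathfrak n=(1+O(1/N))/(2dw^2)$.

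Let $T(x)=T_d(x/2)$, whose leading term is $x^d/2$. Then $\widetilde\LL[T]$ is a polynomial of degree $\ell$ in the entries. A monomial which misses an edge of $\mathcal C$ is orthogonal to $X_{\mathcal C}$. The remaining monomials come from the $2d$ walks that go once around $\mathcal C$. So the orthogonal projection of $\widetilde\LL^\circ[T]$ onto the span of the $X_{\mathcal C}$ is
\[
U=dw\sum_{\mathcal C}X_{\mathcal C},\qquad\text{and}\qquad\E U^2=\frac d2+o(1).
\]

Apply Lemma 3.2(ii) with $r=2$ and $J=0$. Since $\|T\|_R\le CR^d$, the error is $O(q^CR^{2d}N^{-1/2})$, which tends to zero for small $\gamma$. By Proposition 3.4 for the truncated laws, and by (1.2),
\[
\Var\widetilde\LL[T]=\frac d2+o(1),\quad\Cov(\widetilde\LL[p],\widetilde\LL[T])=\frac d2c_d(\varphi)+o(1),\quad\Var\widetilde\LL[p]=O(1).
\]
The first relation shows that $\widetilde\LL^\circ[T]-U\to0$ in $L^2$. The other two then give $\E\{\widetilde\LL[p]U\}=\frac d2c_d(\varphi)+o(1)$. By permutation symmetry, $\vartheta=\E\{\widetilde\LL[p]X_{\mathcal C}\}$ does not depend on $\mathcal C$. Hence
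\[
\mathfrak n\vartheta^2=\frac{(\E\{\widetilde\LL[p]U\})^2}{\E U^2}=\frac d2c_d(\varphi)^2+o(1). \tag{5.3}
\]

Now consider the cycles with one vertex in each of $J_1,\dots,J_\ell$. They form a fraction at least $a^d$ of all cycles in the Wigner case. In the covariance case the fraction is at least $a^d(\lambda a)^d$, and $\lambda\ge1/2$. If $\mathcal C$ is such a cycle and $\omega\ne0$, then some entry on $\mathcal C$ does not occur in $\widetilde W^\omega$, so $\E\{X_{\mathcal C}\Tr p(\widetilde W^\omega)\}=0$. Thus $\E\{X_{\mathcal C}\widetilde D[p]\}=\vartheta$. Bessel's inequality gives $\Var\widetilde D[p]\ge2^{-d}a^\ell\mathfrak n\vartheta^2$, and (5.3) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
By Lemma 3.3 we may assume (3.3). Choose $\gamma\le\epsilon$ small enough for Lemma 5.2, and for Lemma 5.1 with $2\epsilon/\ell$ in place of $\epsilon$. By (3.4) it suffices to bound $\E e^{it\widetilde\LL[p]}$. Given $t$ with $N^\gamma\le|t|\le N^{\ell/2-\epsilon}$, take
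\[
n=\big\lfloor N(N^{\gamma/2}/|t|)^{2/\ell}\big\rfloor,\qquad m=\lfloor aM\rfloor .
\]
Then $n\ge N^{2\epsilon/\ell}$ and $a\le N^{-\gamma/\ell}\le1/(\ell+1)$. Also $u=ta^{\ell/2}$ satisfies $\frac12N^{\gamma/2}\le|u|\le N^{\gamma/2}$. With $Z$ as in Lemma 5.1, Lemma 5.2 gives $\Var Z\ge c>0$. So by Lemmas 2.4 and 5.1,
\[
\big|\E e^{it\widetilde\LL[p]}\big|^{2^\ell}\le|\E e^{iuZ}|\le\exp\Big(1-\frac c2u^2\Big)+O\big(e^{-N^\gamma}\big).
\]
The right side is negligible, and (1.4) follows.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
For $t\in\R^k$ and $j\ge1$ put
\[
\pi_j(t)=\sum_{r=2}^{j+2}\frac{i^r}{r!}\,b_{r,j}(t\cdot\varphi,\dots,t\cdot\varphi;s).
\]
Define polynomials $Q_j$ by the formal identity $\exp(\sum_{j\ge1}y^j\pi_j)=1+\sum_{j\ge1}y^jQ_j$. Define $P_j$ by
\[
\int e^{it\cdot x}g(x)P_j(x;s)\,dx=e^{-V[t\cdot\varphi]/2}Q_j(t).
\]
By Lemma 3.1, the $P_j$ are real polynomials with the properties stated in the theorem. Write
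\[
\Psi_J=g\Big(1+\sum_{j=1}^JN^{-j/2}P_j\Big),\qquad\widehat\Psi_J(t)=\int e^{it\cdot x}\Psi_J(x)\,dx,\qquad\chi(t)=\E e^{it\cdot\LL^\circ[\varphi]} .
\]
Fix an integer $A\ge2k+K+2$, and put $r_1=8A+2$ and $J=3A+r_1$. Let $\gamma\le1/24$ be small enough for Lemma 5.1 with $\ell=0$ and $\epsilon=1$.

\emph{Low frequencies.} We claim that
\[
|\chi(t)-\widehat\Psi_J(t)|\le CN^{-A}\qquad\text{for }|t|\le N^\gamma. \tag{5.4}
\]
We may assume (3.3). Write $t=u\theta$ with $|\theta|=1$, and apply (3.4) and (5.2) to the scalar function $\theta\cdot\varphi$. All estimates are uniform in $\theta$.

For $r\ge3$ we have $|u|^r\le N^{(r-2)/8}$. So by (5.1), the terms with $r>r_1$ in the exponent of (5.2) sum to $O(N^{-A})$. For $r\le r_1$ we use (3.4) to replace $\cum_r(Z)$ by $\cum_r(\LL[\theta\cdot\varphi])$, and then insert (3.5). The exponent becomes
\[
-\frac12V[t\cdot\varphi]+\sum_{j=1}^JN^{-j/2}\pi_j(t)+O(N^{-A}).
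\]
Here we have added the terms of the $\pi_j$ with $r>r_1$, which are $O(N^{-A})$ because $j\ge r-2$. Finally $|N^{-j/2}\pi_j(t)|\le CN^{-3j/8}$. Expanding the exponential to order $J$ therefore leaves an error $O(N^{-3(J+1)/8})$, and (5.4) follows.

\emph{High frequencies.} For each unit vector $\theta$, the function $\theta\cdot\varphi$ is not a polynomial on $[-2,2]$. So $c_d(\theta\cdot\varphi)\ne0$ for some $d\ge2A+4$. By compactness of the unit sphere, $d$ can be chosen from a fixed finite set, with $|c_d(\theta\cdot\varphi)|$ bounded below uniformly in $\theta$. Theorem 1.2 with $\epsilon=\gamma$ now shows that
\[
\chi(t)\text{ is negligible, uniformly for }N^\gamma\le|t|\le N^{A+1}. \tag{5.5}
\]

\emph{Inversion.} Let $\zeta$ be an independent standard Gaussian vector in $\R^k$, and let $\delta=N^{-A}$. By Fourier inversion, the density of $\LL^\circ[\varphi]+\delta\zeta$ differs from $\Psi_J$ at every point by at most
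\[
\int\big|\chi(t)e^{-\delta^2|t|^2/2}-\widehat\Psi_J(t)\big|\,dt\le CN^{k-A}.
\]
To get this bound, use (5.4) for $|t|\le N^\gamma$, then (5.5) up to $N^{A+1}$, and the Gaussian factor beyond that. Note also that $|\widehat\Psi_J(t)|\le Ce^{-c|t|^2}$. Since $|\LL^\circ[\varphi]|\le CN$, both functions have negligible mass outside a ball of radius $CN$. Their $L^1$ distance is therefore $O(N^{2k-A})$.

Let $B$ be convex, and let $B^+$ and $B^-$ be its outer and inner parallel sets at distance $N\delta$. As $\Prob\{|\zeta|\ge N\}$ is negligible, we have, up to negligible errors,
\[
\Prob\{\LL^\circ[\varphi]+\delta\zeta\in B^-\}\le\Prob\{\LL^\circ[\varphi]\in B\}\le\Prob\{\LL^\circ[\varphi]+\delta\zeta\in B^+\}.
\]
The function $|\Psi_J|$ is bounded by a multiple of a fixed Gaussian density. The Gaussian measure of $B^+\setminus B^-$ is $O(N\delta)$, uniformly over convex sets \cite[Corollary 3.2]{BR}. Hence
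\[
\Prob\{\LL^\circ[\varphi]\in B\}=\int_B\Psi_J(x)\,dx+O(N^{2k+1-A}).
\]
Dropping the terms with $K<j\le J$ costs $O(N^{-(K+1)/2})$, and we obtain (1.3). The converse is proved in the Appendix.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma 2.3]
Let $F(u)=\sum_jF_ju^j$ be the exponential in the statement. It is entire, and it has the same Taylor coefficients as $\E e^{iuZ}$ up to order $r_0$. On the circle $|u|=\rho$ we have $|F|\le e^{1+r_0/2}$, so $|F_j|\le e^{1+r_0/2}\rho^{-j}$. For $|u|\le\rho/e^2$, the terms of $F$ of degree at least $r_0$ therefore sum to at most $2e^{1-3r_0/2}$ in absolute value. Since $r_0$ is even and $u$ is real, the corresponding Taylor remainder of $\E e^{iuZ}$ is at most
\[
\frac{|u|^{r_0}\,\E Z^{r_0}}{r_0!}=|F_{r_0}||u|^{r_0}\le e^{1-3r_0/2}.
\]
Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma 3.3]
The Daleckii--Krein formula expresses the derivatives of $S\mapsto\Tr\varphi_i(S)$, on symmetric matrices, through divided differences of $\varphi_i'$. It shows that the $h$-th derivative, in directions of operator norm one, is $O(N^h)$ for $h\le3$. So the third derivative of $G(\Tr\varphi(S))$ is $O(\|G\|N^3)$. Replacing $W$ by $H=W+sI$ changes this function by $O(\|G\|N^{3/2}M^{-1/2})$.

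Let $x_1^T,\dots,x_M^T$ be the rows of $X$. Then $H$ is the sum of the $M$ independent centered matrices $(x_jx_j^T-I)/\sqrt{MN}$. Replace them one at a time by Gaussian matrices with the same covariance. The third moments of the norms are $O(N^3(MN)^{-3/2})$. By Taylor's formula, the total change of the expectation is $O(\|G\|N^{9/2}M^{-1/2})$. The law of the resulting Gaussian matrix does not depend on $M$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of the converse in Theorem 1.1]
Let the entry law have finite support, and let $M=2N$. Suppose that $\theta\cdot\varphi$ agrees on $[-2,2]$ with a polynomial $p$, where $|\theta|=1$.

The trace $\Tr(X^TX)^h$ is a sum of $(MN)^h$ terms, each taking values in a fixed finite set. So it takes only polynomially many values in $N$, and the same is true of $\LL[p]$. Hence $\LL[p]$ has an atom of mass at least $N^{-C_3}$, for a constant $C_3$.

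By eigenvalue rigidity \cite[Theorem 2.10]{BEKYY}, the spectrum of $W$ lies in $[-2-N^{-1/2},2+N^{-1/2}]$ outside an event of negligible probability. The function $\theta\cdot\varphi-p$ vanishes on $[-2,2]$, and to infinite order at $\pm2$. So $\LL[\theta\cdot\varphi]-\LL[p]$ is negligible outside that event.

It follows that for every $A$ and all large $N$, some slab $\{x:|\theta\cdot x-x_0|\le N^{-A}\}$ contains $\LL^\circ[\varphi]$ with probability at least $\frac12N^{-C_3}$. An expansion (1.3), with any Gaussian density $g$, would bound this probability by $C(N^{-A}+N^{-(K+1)/2})$. This is impossible when $A$ and $K$ are large.
\end{proof}

\end{document}
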